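\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[bookmarks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{{\mathcal E}}
\newcommand{\uw}{{\underline w}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal quantitative rigidity without ellipticity, and stability of Aviles--Giga zero-energy states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nondegenerate curves $K\subset\R^{2\times2}$ without rank-one connections which are nowhere elliptic, such as the curves associated with the Aviles--Giga functional and with Burgers' equation. Leaving aside one topological type of closed curves, we prove
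\begin{align*}
\inf_{Dv\in K}\int_{B_{1/2}}|X-Dv|^2\,dx\leq C\Big(|\curl X|(B_1)+\|\dist(X,K)\|_{L^{4/3}(B_1)}^{2/3}\Big)
\end{align*}
for all uniformly bounded matrix fields $X$. Both exponents are optimal. This gives a Friesecke--James--M\"uller estimate with exponent $1/3$ for these inclusions. It also shows that the Jin--Kohn entropy productions control, linearly and with no boundary condition, the squared $L^2$ distance to the zero-energy states of the Aviles--Giga functional. The proof combines a blow-up to Burgers' equation on thin rectangles with a stopping-time argument along approximate characteristics.
\end{abstract}

\section{Introduction}

A map whose gradient takes values in $K=SO(n)$ is affine. Friesecke, James and M\"uller \cite{FJM02} showed that this classical fact is stable:
\begin{align}\label{eq:FJM}
\inf_{M\in K}\int_{B_{1/2}}|Du-M|^2\,dx\leq C\int_{B_1}\dist^2(Du,K)\,dx,
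\end{align}
and for $SO(n)$ one may even integrate over $B_1$ on the left. Lamy, Lorent and Peng \cite{LLP24} proved \eqref{eq:FJM} for every smooth closed curve $K\subset\R^{2\times2}$ which has no rank-one connections and is \emph{elliptic}, meaning that its tangent lines contain no rank-one matrix. For submanifolds in higher dimensions see Borken \cite{B26}.

The problem that motivated \cite{LLP24} lies outside this theory. The zero-energy states of the Aviles--Giga functional correspond to the solutions of a differential inclusion into a curve \emph{all} of whose tangent lines have rank one \cite{LLP20}. A quantitative estimate for this inclusion was proposed in \cite{LLP20}, and is named as a goal in \cite{LLP24}. It cannot have the form \eqref{eq:FJM}: the exact solutions form an infinite-dimensional family, some of them are singular, and the linearized inclusion has no rigidity. Here we prove such an estimate, with optimal exponents, for a general class of curves.

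Throughout, $K\subset\R^{2\times2}$ is a smooth compact connected curve, with or without boundary, whose tangent lines are spanned by rank-one matrices, and which satisfies
\begin{align}\label{eq:quartic}
\det(A-B)\geq c\,|A-B|^4\qquad\forall A,B\in K
\end{align}
for some $c>0$. This is the nondegeneracy condition under which the exact solutions were classified in \cite{LLP24b}. If $\gamma$ parametrizes $K$ and $\gamma'=a\otimes n$, then
\begin{align}\label{eq:expand}
\det(\gamma(\theta+s)-\gamma(\theta))=\tfrac1{12}(a\wedge a')(n\wedge n')\,s^4+O(s^5).
\end{align}
So the kernel of $\gamma'$ rotates with nonzero speed, and we can use its angle as parameter:
\begin{align*}
\gamma'(\theta)=a(\theta)\otimes n(\theta),\quad a\wedge a'>0,\quad e(\theta)=(\cos\theta,\sin\theta),\quad n(\theta)=(-\sin\theta,\cos\theta).
\end{align*}
The parameter set $J$ is a compact interval or, if $K$ is closed, the circle $\R/k\pi\Z$ for an integer $k\geq1$. We write $|\theta-\theta'|$ for the distance in $J$. \emph{For closed curves we assume $k\geq2$.} The Aviles--Giga curve has $k=2$.

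\begin{theorem}\label{t:grad}
For any $u\in H^1(B_1;\R^2)$ there is a Lipschitz map $v\colon B_{1/2}\to\R^2$ with $Dv\in K$ a.e.\ and
\begin{align*}
\|Du-Dv\|_{L^2(B_{1/2})}\leq C\Big(\|\dist(Du,K)\|_{L^2(B_1)}^{1/3}+\|\dist(Du,K)\|_{L^2(B_1)}\Big),
\end{align*}
where $C=C(K)$.
\end{theorem}

We deduce this from an estimate for fields which need not be gradients, in the spirit of the extension of \eqref{eq:FJM} by M\"uller, Scardia and Zeppieri \cite{MSZ14}. Let $X\colon B_1\to\R^{2\times2}$ and $\theta\colon B_1\to J$ be measurable, with $|X|\leq M$ and $\curl X$ a measure. We set
\begin{align*}
&N=X-\gamma(\theta),\qquad \mu=|\curl X|,\qquad \omega=|N|^2+|\cof\gamma'(\theta):N|^{4/3},\\
&\E(U)=\mu(U)+\Big(\int_U\omega\,dx\Big)^{1/2}.
\end{align*}
The quantity $\E$ scales like a length. We call a function $\bar\theta$ with values in $J$ \emph{exact} if $\curl\gamma(\bar\theta)=0$.

\begin{theorem}\label{t:main}
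There is an exact $\bar\theta\colon B_{1/2}\to J$ such that
\begin{align}\label{eq:main}
\int_{B_{1/2}}|\theta-\bar\theta|^2\,dx\leq C\,\E(B_1),
\end{align}
where $C=C(K,M)$. In particular,
\begin{align}\label{eq:mainX}
\inf_{Dv\in K}\int_{B_{1/2}}|X-Dv|^2\,dx\leq C\Big(|\curl X|(B_1)+\|\dist(X,K)\|_{L^{4/3}(B_1)}^{2/3}\Big).
\end{align}
\end{theorem}

Our main application concerns the Aviles--Giga energy
\begin{align*}
AG_\e(\varphi)=\int_{B_1}\Big(\e|D^2\varphi|^2+\frac1\e(1-|\nabla\varphi|^2)^2\Big)\,dx .
\end{align*}
Its \emph{zero-energy states} in a disk are the $C^{1,1}_{\rm loc}$ solutions of $|\nabla\varphi|=1$ and the cones $\pm|x-z|+\mathrm{const}$, by a theorem of Jabin, Otto and Perthame \cite{JOP02}. Identify $\R^2$ with $\C$, and for $p\in\C$ let $\Sigma(p)$ be the matrix of the linear map
\begin{align}\label{eq:Sigma}
\xi\mapsto\big(1-\tfrac12|p|^2\big)\,p\,\xi-\tfrac16p^3\,\bar\xi .
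\end{align}
Up to normalization, the components of $\curl\Sigma(\nabla\varphi)$ are the two entropy productions of Jin and Kohn \cite{JK00,ADM99}.

\begin{theorem}\label{t:AG}
There is a universal constant $C$ such that, with infima taken over all zero-energy states $\varphi_0$ in $B_{1/2}$,
\begin{align*}
\inf_{\varphi_0}\int_{B_{1/2}}|\nabla\varphi-\nabla\varphi_0|^2\,dx&\leq C\,|\curl\Sigma(\nabla\varphi)|(B_1)&&\text{if }|\nabla\varphi|=1\text{ a.e.},\\
\inf_{\varphi_0}\int_{B_{1/2}}|\nabla\varphi-\nabla\varphi_0|^2\,dx&\leq C\Big(AG_\e(\varphi)+\sqrt{\e\,AG_\e(\varphi)}\Big)&&\text{if }\varphi\in H^2(B_1),\ 0<\e\leq1.
\end{align*}
\end{theorem}

\begin{remark}\label{r:burgers}
The matrices with rows $(-s^2/2,\,s)$ and $(-s^3/3,\,s^2/2)$, for $|s|\leq M$, form an admissible curve $K$. Hence any weak solution of $\partial_ts+\partial_y(s^2/2)=0$ in $B_1$ with $|s|\leq M$ is, in $B_{1/2}$, within squared $L^2$ distance $C(M)\,|\partial_t(s^2/2)+\partial_y(s^3/3)|(B_1)$ of a classical solution.
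\end{remark}

These results are optimal in the following sense (see Section~\ref{s:examples}):
\begin{itemize}
\item Fine laminates show that the exponent $1/3$ in Theorem~\ref{t:grad}, and the exponent $2/3$ in \eqref{eq:mainX}, cannot be increased.
\item A single weak jump shows that the linear dependence on $|\curl X|$, on the entropy productions and on $AG_\e$ cannot be improved.
\end{itemize}
We do not treat partially elliptic curves, nor closed curves with $k=1$, whose exact solutions have an additional type of singularity \cite{LLP24b}.

Earlier quantitative results for the Aviles--Giga functional, due to Lorent \cite{L14} and to Lamy and Marconi \cite{LM22}, impose boundary conditions under which the only zero-energy state is the vortex in a disk, and compare with that state. For Burgers' equation, Lamy and Otto \cite{LO18} bound the distance to entropy solutions by a small power of the positive part of the entropy production; see also \cite{CLM21}. That one-sided problem is different from Remark~\ref{r:burgers}, and we do not address it.

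The proofs of \eqref{eq:FJM} in \cite{FJM02,LLP24} go through an elliptic equation and a Korn inequality. Neither is available here. We use instead that $K$, magnified anisotropically around any of its points, converges to the curve of Remark~\ref{r:burgers}. Therefore, on a rectangle of aspect ratio $\delta$ on which $\theta$ oscillates by $O(\delta)$ and the error is small, $\theta$ resembles a solution of Burgers' equation which conserves one entropy. Such solutions are Lipschitz, by a theorem of De Lellis, Otto and Westdickenberg \cite{DOW04}. We show that this allows us to double the length of the rectangle while keeping its width. A stopping-time argument, which borrows from Caffarelli and Peral \cite{CP98} the idea of combining compactness with coverings, then produces approximate characteristics of unit length, each with its own precision. The outcome is the following local estimate, in which
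\begin{align*}
\osc(B)=\min_{\alpha\in J}\Big(\fint_B|\theta-\alpha|^4\,dx\Big)^{1/4}.
\end{align*}

\begin{proposition}\label{p:local}
There are $\e_0,c_0,C>0$, depending only on $K$ and $M$, such that if $\osc(B_1)\leq\e_0$ and $\E(B_1)\leq\e_0$, then there is a $C$-Lipschitz exact $\bar\theta\colon B_{c_0}\to J$ with
\begin{align*}
\int_{B_{c_0}}|\theta-\bar\theta|^2\,dx\leq C\,\E(B_1).
\end{align*}
\end{proposition}

The local solutions cannot simply be patched into an exact one. We glue them into an approximate solution, and then either straighten its characteristics or compare it with a vortex by a relative entropy computation, as in \cite{D79}.

Section~\ref{s:basic} collects the structure of exact solutions and the compactness lemmas. Proposition~\ref{p:local} is proved in Section~\ref{s:local} and the three theorems in Section~\ref{s:proof}. Section~\ref{s:examples} contains the examples. Unless stated otherwise, constants denoted by $C$ or implicit in $\lesssim$ depend only on $K$ and $M$.

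\section{Basic ingredients: exact solutions and compactness}\label{s:basic}

For Lipschitz $\theta$ we have $\curl\gamma(\theta)=(e(\theta)\cdot\nabla\theta)\,a(\theta)$. So a locally Lipschitz function is exact if and only if it is constant along segments directed by $e(\theta)$. If $k=2$, the \emph{vortices} $\arg(x-z)$ and $\arg(x-z)+\pi$ are exact as well. There are no other examples.

\begin{lemma}[Lamy, Lorent and Peng \cite{LLP24b}]\label{l:exact}
Let $\theta$ be exact in a disk $B$. Then either $\theta$ is locally Lipschitz in $B$, or $k=2$ and $\theta$ is a vortex with center $z\in B$.
\end{lemma}

In the first case the chords of $B$ on which $\theta$ is constant do not cross. Hence
\begin{align}\label{eq:lip}
|\nabla\theta(x)|\leq C/\dist(x,\partial B).
\end{align}

\begin{lemma}\label{l:compact}
If $|X_j|\leq M$ and $\E_j(B_1)\to0$, then a subsequence of $\theta_j$ converges in $L^4(B_1)$ to an exact function.
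\end{lemma}

\begin{proof}
This is the argument of \cite{S93}. The sequence $\curl X_j$ is bounded in $W^{-1,\infty}$ and tends to zero as measures, so it tends to zero in $H^{-1}_{\rm loc}$. By the div-curl lemma, the Young measure $\nu_x$ of $X_j$ satisfies $\iint\det(A-B)\,d\nu_x(A)\,d\nu_x(B)=0$. It is supported in $K$, so it is a Dirac mass by \eqref{eq:quartic}.
\end{proof}

\begin{lemma}\label{l:osc}
For every $\beta>0$ there is $\e>0$ such that, if $\osc(B_r(x))\leq\e$, then $\osc(B_s(x))\leq\beta$ whenever $\E(B_r(x))/\e\leq s\leq r$.
\end{lemma}

\begin{proof}
Let $b>0$ be small. An exact function with $\osc(B_1)\leq b$ is not a vortex centered in $B_1$. By \eqref{eq:lip} it satisfies $\osc(B_\kappa)\leq b/2$ for $\kappa=b/C$. By Lemma~\ref{l:compact} and scaling, there is $\e\in(0,b]$ such that $\osc(B_r)\leq b$ and $\E(B_r)\leq\e r$ imply $\osc(B_{\kappa r})\leq b$. Iterating, we get $\osc(B_s)\leq\kappa^{-1/2}b=(Cb)^{1/2}$ for all $s$ in the stated range. It remains to choose $b$ small.
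\end{proof}

For $\alpha\in J$ and $0<w\leq\ell$ we define the \emph{tube}
\begin{align*}
T(x,\alpha;\ell,w)=\{x+t\,e(\alpha)+y\,n(\alpha)\colon|t|<\ell,\ |y|<w\}.
\end{align*}
We write $\lambda T$ for its dilation by $\lambda$ about $x$, and we set $Q=(-1,1)^2$.

\begin{lemma}\label{l:blowup}
Let $(X_j,\theta_j)$, with $|X_j|\leq M$, be defined on $T_j=T(0,\alpha_j;1,\delta_j)$, where $\delta_j\to0$. Assume that
\begin{align*}
\fint_{T_j}|\theta_j-\alpha_j|^4\,dx=O(\delta_j^4),\qquad\mu_j(T_j)=o(\delta_j^3),\qquad\int_{T_j}\omega_j\,dx=o(\delta_j^5).
\end{align*}
Represent $\theta_j-\alpha_j$ by a real number $s_j$ of least modulus, and set
\begin{align*}
\sigma_j(t,y)=\delta_j^{-1}s_j\big(t\,e(\alpha_j)+\delta_jy\,n(\alpha_j)\big),\qquad(t,y)\in Q.
\end{align*}
Then a subsequence of $\sigma_j$ converges in $L^4_{\rm loc}(Q)$ to a locally Lipschitz function $\sigma$, which is constant on the chord of $Q$ through $(t,y)$ with slope $\sigma(t,y)$, for every $(t,y)\in Q$.
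\end{lemma}

\begin{proof}
We often drop the index $j$, and we evaluate $a,a',e,n$ at $\alpha$. Define the coordinates of a matrix $Y$ by
\begin{align*}
Yn=Y_1a+Y_3a',\qquad Ye=-Y_2a-Y_4a'.
\end{align*}
Then $\det Y=(a\wedge a')(Y_1Y_4-Y_2Y_3)$ and $\cof\gamma'(\alpha):Y=(a\wedge a')Y_4$. In the variables $te+yn$, the curl of a field $Y$ is $(\partial_tY_1+\partial_yY_2)a+(\partial_tY_3+\partial_yY_4)a'$.

\emph{Step 1: rescaling.} Put $(p_1,p_2,p_3,p_4)=(1,2,2,3)$. Integrating $\gamma'$, we find that the coordinates of $\Gamma(s)=\gamma(\alpha+s)-\gamma(\alpha)$ are
\begin{align*}
\Gamma_i(s)=\frac{s^{p_i}}{p_i}\,(1+O(s)),\qquad i=1,\ldots,4,
\end{align*}
uniformly in $\alpha$. Let $Y=X-\gamma(\alpha)=\Gamma(s)+N$, and let $Z_i=\delta^{-p_i}Y_i$, viewed as a function on $Q$. Since $N$ is bounded, $|N|^4\lesssim|N|^2\leq\omega$. Moreover $|N_4|\lesssim\omega^{3/4}+|s||N|$. The assumptions and H\"older's inequality thus give
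\begin{align}\label{eq:Z}
Z_i-\delta^{-p_i}\Gamma_i(\delta\sigma_j)\to0\quad\text{in }L^{4/p_i}(Q).
\end{align}
They also give $|\partial_tZ_3+\partial_yZ_4|(Q)\lesssim\delta^{-3}\mu(T)\to0$.

\emph{Step 2: a continuous potential.} Fix $\lambda<1$; constants in this step may depend on it. In the original variables, let $\mu_1$ be the restriction of $\partial_tY_1+\partial_yY_2$ to $T$, and let $F=(F_1,F_2)$ be the gradient of its Newtonian potential. Then $\|F\|_{L^q(T)}\leq C_q\mu(T)\leq C_q\delta^3$ for $q<2$.

We also have $\|F\|_{L^p(\lambda T)}\leq C_p$ for $p<\infty$. Indeed, $F$ is a gradient, $\dv F=\dv(Y_1,Y_2)$ in $T$, and $Y$ is bounded. On a disk $B\subset T$ of radius $(1-\lambda)\delta$, the interior Calder\'on--Zygmund estimate therefore gives
\begin{align*}
\Big(\fint_{\frac12B}|F|^p\Big)^{1/p}\leq C_p\Big(1+\fint_B|F|\Big)\leq C_p\big(1+\mu(T)/\delta\big)\leq C_p .
\end{align*}
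Interpolating with $q$ close to $2$ and $p$ large, we get $\int_{\lambda T}(|F|^2+|F|^4)\,dx\lesssim\delta^{11/2}$. So, in the rescaled variables, $F_1/\delta\to0$ in $L^4(\lambda Q)$ and $F_2/\delta^2\to0$ in $L^2(\lambda Q)$.

Since $(Y_1,Y_2)-F$ is divergence-free, there is $h_j$ on $\lambda Q$, with zero mean, such that
\begin{align*}
\partial_yh_j=Z_1-F_1/\delta,\qquad\partial_th_j=-Z_2+F_2/\delta^2.
\end{align*}
These derivatives are bounded in $L^4$ and $L^2$ respectively. By Poincar\'e's inequality, the mean oscillation of $h_j$ on a box with sides $\rho^2$ in $t$ and $\rho$ in $y$ is $O(\rho^{1/4})$. Hence $h_j$ is bounded in a local H\"older space, and a subsequence converges locally uniformly.

\emph{Step 3: strong convergence.} Let $\nu$ be the Young measure of a subsequence of $\sigma_j$, and let $m_p$ denote its $p$-th moment. By \eqref{eq:Z}, $Z_i$ converges weakly in $L^{4/p_i}$ to $\bar Z_i=m_{p_i}/p_i$, and
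\begin{align}\label{eq:limiteq}
\partial_t\bar Z_1+\partial_y\bar Z_2=0,\qquad\partial_t\bar Z_3+\partial_y\bar Z_4=0.
\end{align}
For $0\leq\chi\in C_c^\infty(\lambda Q)$ we have, by mollifying $h_j$,
\begin{align*}
\int\chi\,(Z_4\partial_yh_j+Z_3\partial_th_j)=-\int h_j(Z_4\partial_y\chi+Z_3\partial_t\chi)-\int\chi h_j\,d(\partial_tZ_3+\partial_yZ_4).
\end{align*}
We pass to the limit on the right-hand side and integrate by parts back, using \eqref{eq:limiteq}. With $P_j(\sigma)=\delta^{-4}(\Gamma_1\Gamma_4-\Gamma_2\Gamma_3)(\delta\sigma)$, this yields
\begin{align*}
\lim\int\chi P_j(\sigma_j)=\int\chi\Big(\frac{m_1m_3}3-\frac{m_2^2}4\Big)=\int\chi\Big(\frac{m_4}{12}-\frac1{24}\iint(\sigma-\sigma')^4\,d\nu\,d\nu\Big).
\end{align*}
Now $P_j(\sigma)\to\sigma^4/12$ locally uniformly, and $P_j(\sigma)\geq c'\sigma^4$ with $c'>0$ by \eqref{eq:quartic}. Fatou's lemma for Young measures, applied to $P_j(\sigma_j)-c'\sigma_j^4\geq0$, gives
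\begin{align*}
c'\limsup\int\chi\sigma_j^4\leq c'\int\chi m_4-\frac1{24}\int\chi\iint(\sigma-\sigma')^4\,d\nu\,d\nu .
\end{align*}
Since $\liminf\int\chi\sigma_j^4\geq\int\chi m_4$, the measure $\nu$ is a Dirac mass and $\sigma_j\to\sigma$ strongly in $L^4_{\rm loc}(Q)$.

\emph{Step 4: the limit.} By \eqref{eq:limiteq}, $\sigma$ solves
\begin{align*}
\partial_t\sigma+\partial_y(\sigma^2/2)=0,\qquad\partial_t(\sigma^2/2)+\partial_y(\sigma^3/3)=0.
\end{align*}
By \cite{DOW04}, an $L^4_{\rm loc}$ solution of the first equation in an open set, with $\partial_t(\sigma^2/2)+\partial_y(\sigma^3/3)\leq0$, is locally bounded and is an entropy solution. This applies to $\sigma$ and to $-\sigma(-t,y)$. Oleinik's one-sided estimate then bounds $\partial_y\sigma$ locally from above and from below. So $\sigma$ is locally Lipschitz, and constant along its characteristics.
\end{proof}

\section{Proof of Proposition~\ref{p:local}}\label{s:local}

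We say that a tube $T=T(x,\alpha;\ell,w)$ is \emph{flat} if
\begin{align*}
\fint_T|\theta-\alpha|^4\,dx\leq(w/\ell)^4 .
\end{align*}
The first two lemmas are purely geometric.

\begin{lemma}\label{l:overlap}
Let $T=T(x,\alpha;\ell,w)$ and $T'=T(x',\alpha';\ell',w')$ be flat, with $x'\in\frac12T$, $\ell'\leq\ell$ and $w/2\leq w'\leq2w$. Then $|\alpha-\alpha'|\leq C_1w/\ell'$ for a universal constant $C_1$.
\end{lemma}

\begin{proof}
We may assume $\phi=|\alpha-\alpha'|\geq w/\ell'$. The points $x'+te(\alpha')+yn(\alpha')$ with $|t|<w/(4\phi)$ and $|y|<w/4$ then belong to $T\cap T'$. Hence
\begin{align*}
\phi^4\,\frac{w^2}{4\phi}\leq8\int_T|\theta-\alpha|^4\,dx+8\int_{T'}|\theta-\alpha'|^4\,dx\leq C\,\frac{w^5}{\ell'^3}.&\qedhere
\end{align*}
\end{proof}

From now on we fix $A=2^8$.

\begin{lemma}\label{l:chain}
There is a universal $\Lambda$ with the following property. Let $\delta=w/\ell$, let $G$ be a set in which every point $z$ is the center of a flat tube $T_z=T(z,\alpha_z;\ell,w)$, and let $x\in G$.
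\begin{itemize}
\item[(i)] If $AT_x\subset G$, then $|\alpha_z-\alpha_x|\leq\Lambda\delta$ for all $z\in AT_x$, and $\fint_{AT_x}|\theta-\alpha_x|^4\leq(\Lambda\delta)^4$.
\item[(ii)] Otherwise there are $z\in G$ and $z'\in AT_x\setminus G$ with $|\alpha_z-\alpha_x|\leq\Lambda\delta$ and $z'\in\frac12T_z$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the coordinates $(t,y)$ of $T_x$. If $z\in G$ and $|\alpha_z-\alpha_x|\leq m\delta$ with $m\geq1$, then
\begin{align}\label{eq:box}
\{|t-t_z|\leq\ell/(5m),\ |y-y_z|\leq w/5\}\subset\tfrac12T_z .
\end{align}
Given $\hat z\in AT_x$, we move from $z_0=x$ to $\hat z$ by the steps $z_{i+1}=z_i+(\hat z-x)/(5Am_i)$, where $m_i=1+C_1i$, shortening the last step. Since $\sum1/m_i$ diverges, the number of steps is universally bounded. As long as the points $z_i$ belong to $G$, induction with \eqref{eq:box} and Lemma~\ref{l:overlap} gives $|\alpha_{z_i}-\alpha_x|\leq C_1i\delta$ and $z_{i+1}\in\frac12T_{z_i}$. This proves (ii) and the first part of (i). In case (i), \eqref{eq:box} also shows that $AT_x$ is covered by a universally bounded number of tubes $T_z$, which gives the second part.
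\end{proof}

The next lemma is the step at which the equation is used.

\begin{lemma}\label{l:double}
There are $\delta_0,\eta>0$ with the following property. Let $T=T(x,\alpha;\ell,w)$ be flat with $\delta=w/\ell\leq\delta_0$, and assume
\begin{align*}
\fint_{AT}|\theta-\alpha|^4\,dx\leq(\Lambda\delta)^4,\qquad\mu(AT)\leq\eta\,\frac{w^3}{\ell^2},\qquad\int_{AT}\omega\,dx\leq\eta\,\frac{w^5}{\ell^3}.
\end{align*}
Then $T(x,\alpha';2\ell,w)$ is flat for some $\alpha'\in J$.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $\delta\to0$ and $\eta\to0$. We scale so that $A\ell=1$ and apply Lemma~\ref{l:blowup} on $AT$. As $T$ is flat, $\fint_{Q/A}\sigma^4\leq1$, so there is $z_1\in Q/A$ with $|\sigma(z_1)|\leq1$. Let $L_1$ be the characteristic through $z_1$.

A point $z\in3Q/A$ lies at vertical distance at most $8/A$ from $L_1$. If $|\sigma(z)-\sigma(z_1)|>64/A$, the characteristic through $z$ meets $L_1$ within time $1/8$, hence inside $Q$. This is impossible. Thus $|\sigma-\sigma(z_1)|\leq64/A=1/4$ on $3Q/A$.

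Let $\alpha'$ be the point of $J$ nearest to $\alpha+\delta\sigma(z_1)$. In the rescaled variables, $T'=T(x,\alpha';2\ell,w)$ is contained in $3Q/A$ and fills $2/9$ of its area. Therefore
\begin{align*}
\limsup\ \delta^{-4}\fint_{T'}|\theta-\alpha'|^4\,dx\leq\tfrac92\cdot4^{-4}<2^{-4},
\end{align*}
so $T'$ is eventually flat. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local} completed]
Write $\E=\E(B_1)$, and let $\alpha_0$ attain the minimum in $\osc(B_1)$. If $\E=0$, the claim follows from Lemma~\ref{l:exact} and \eqref{eq:lip}, so we assume $\E>0$. We take $\delta_0$ as in Lemma~\ref{l:double}, dyadic and small, and then $\e_0$ small in terms of $\delta_0$. In Steps 1--3 the constants $C$ in the estimates on directions are universal. Let $\ell_*=1/(8A)$, and let $\uw$ be the dyadic number with $\E^{1/2}\leq\uw<2\E^{1/2}$.

\medskip\noindent\textbf{Step 1.} \emph{Regular points.} A \emph{shape} is a pair of dyadic numbers $(\ell,w)$ with $\ell\leq\ell_*$ and $\uw\leq w\leq\delta_0\ell$. Every $x\in B_{1/2}$ is the center of a flat tube of each shape with $w=\delta_0\ell$. Indeed, such a tube fills a fixed fraction of $B_{2\ell}(x)$, and Lemma~\ref{l:osc} applies in $B_{1/2}(x)$ because $\ell\geq\E^{1/2}\gg\E$.

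Whenever $x$ is the center of a flat tube of shape $(\ell,w)$, we choose one and denote its direction by $\alpha(x;\ell,w)$. For $\e_0$ small,
\begin{align}\label{eq:top}
|\alpha(x;\ell_*,\delta_0\ell_*)-\alpha_0|\leq2\delta_0 .
\end{align}
Given a shape $(\ell,w)$, we call $x\in B_{1/2}$ \emph{$(\ell,w)$-regular} if it is the center of a flat tube of every shape $(\ell',w')$ with $\ell'\leq\ell$ and $w'\geq w$. One passes from $(\ell,w)$ to $(\ell',w')$ by halving lengths and doubling widths, and each such operation doubles the aspect ratio. So Lemma~\ref{l:overlap} gives, at an $(\ell,w)$-regular point,
\begin{align}\label{eq:consistent}
|\alpha(x;\ell',w')-\alpha(x;\ell,w)|\leq Cw'/\ell'.
\end{align}

We call $(x,\ell,w)$ \emph{critical} if $x$ is $(\ell,w)$-regular, $\ell<\ell_*$, and no flat tube of shape $(2\ell,w)$ is centered at $x$. We claim:
\begin{itemize}
\item[$(*)$] If $x\in B_{1/2}$ is not $(\ell,w)$-regular, there is a critical triple $(x,\ell',w')$ with $\ell'\leq\ell/2$ and $w'\geq w$, such that $x$ is $(\ell',w)$-regular.
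\end{itemize}
To see this, consider the shapes with length at most $\ell$ and width at least $w$ for which there is no flat tube at $x$. Choose one, $(2\ell',w')$, of minimal length. Its aspect ratio is not $\delta_0$, so $(\ell',w')$ is a shape, and $(*)$ follows from minimality.

\medskip\noindent\textbf{Step 2.} \emph{Locating the error.} To a critical triple we associate the tube $T=T(x,\alpha(x;\ell,w);\ell,w)$. We call the triple, and $T$, \emph{terminal} if all points of $AT$ are $(\ell,w)$-regular. By Lemmas~\ref{l:chain}(i) and~\ref{l:double}, a terminal tube satisfies
\begin{align}\label{eq:terminal}
\mu(AT)\geq\eta\,\frac{w^3}{\ell^2}\qquad\text{or}\qquad\int_{AT}\omega\,dx\geq\eta\,\frac{w^5}{\ell^3}.
\end{align}

For $x\in B_{1/4}$, let $w(x)$ be the smallest $w$ such that $x$ is $(\ell_*,w)$-regular. Suppose $w(x)>\uw$. By $(*)$ there is a critical triple $(x_1,\ell_1,w_1)$ with $x_1=x$ and $w_1=w(x)/2$. Given a critical triple $(x_i,\ell_i,w_i)$, we denote its tube by $T_i$, its direction by $\alpha_i$, and we set $\delta_i=w_i/\ell_i$.

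If $T_i$ is not terminal, we apply Lemma~\ref{l:chain}(ii) to the set of $(\ell_i,w_i)$-regular points, and then $(*)$ at the resulting point $x_{i+1}=z'\in AT_i$. This gives a critical triple $(x_{i+1},\ell_{i+1},w_{i+1})$ with $\ell_{i+1}\leq\ell_i/2$ and $w_{i+1}\geq w_i$. The point $x_{i+1}$ is $(\ell_{i+1},w_i)$-regular and lies in $\frac12T_z$. Lemma~\ref{l:overlap} and \eqref{eq:consistent} therefore give
\begin{align*}
|\alpha_{i+1}-\alpha_i|\leq|\alpha_{i+1}-\alpha(x_{i+1};\ell_{i+1},w_i)|+|\alpha(x_{i+1};\ell_{i+1},w_i)-\alpha_z|+\Lambda\delta_i\leq C\delta_{i+1}.
\end{align*}
All the tubes $AT_i$ stay in $B_{1/2}$, since $\sum2A\ell_i\leq1/4$. There are finitely many shapes, so the process stops at a terminal tube $T$, with direction $\alpha_T$, shape $(\ell_T,w_T)$ and aspect ratio $\delta_T$.

As $\delta_{i+1}\geq2\delta_i$, we have $|\alpha_i-\alpha_T|\leq C\delta_T$ for all $i$. The displacement $x_{i+1}-x_i$ thus has a component at most $Aw_i+CA\ell_i\delta_T\leq C\ell_i\delta_T$ along $n(\alpha_T)$. Summing, we obtain the first two of the properties
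\begin{align}\label{eq:shadow}
\dist(x,\text{axis of }T)\leq C\delta_T,\qquad w(x)\leq2w_T,\qquad|\alpha_T-\alpha_0|\leq C\delta_0\leq\tfrac12 ,
\end{align}
where the axis is the full line. For the third, compare $\alpha_1$ with $\alpha(x;2\ell_1,2w_1)$ by Lemma~\ref{l:overlap}, and use \eqref{eq:consistent} and \eqref{eq:top} at the $(\ell_*,2w_1)$-regular point $x$.

\medskip\noindent\textbf{Step 3.} \emph{Covering.} Fix a length $\ell$, and consider the terminal tubes of that length produced in Step~2. We select among them, greedily by decreasing width, a maximal family for which the dilates $AT$ are disjoint. For any other such tube $T'$ there is a selected $T$ with $w_T\geq w_{T'}$ and a point $z\in AT\cap AT'$. By Lemma~\ref{l:chain}(i),
\begin{align*}
|\alpha(z;\ell,w_T)-\alpha_T|\leq\Lambda\delta_T,\qquad|\alpha(z;\ell,w_{T'})-\alpha_{T'}|\leq\Lambda\delta_{T'} .
\end{align*}
Since $z$ is $(\ell,w_{T'})$-regular, \eqref{eq:consistent} gives $|\alpha_T-\alpha_{T'}|\leq C\delta_T$. Hence, after increasing $C$, every $x\in B_{1/4}$ with $w(x)>\uw$ satisfies \eqref{eq:shadow} for a selected tube $T$.

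Because $w_T^2\geq\E$, the alternative \eqref{eq:terminal} implies
\begin{align*}
w_T^2\,\delta_T\lesssim\ell_T\,\mu(AT)+\frac{\ell_T^2}{\E}\int_{AT}\omega\,dx .
\end{align*}
We sum over the selected tubes of a given length, and then over the dyadic lengths, to get $\sum_Tw_T^2\delta_T\lesssim\E$.

We now restrict to the points $x_y=y\,n(\alpha_0)$ with $y\in I_0=[-c_1,c_1]$, where $c_1=\delta_0\ell_*/16$, and write $w(y)=w(x_y)$. By the last property in \eqref{eq:shadow}, the first one confines $y$ to an interval of length $C\delta_T$. To this interval we attach the width $2w_T$, and to $I_0$ we attach the width $\uw$. We obtain a family of pairs $(I,W)$ with $W\leq|I|$ and $W\leq\delta_0\ell_*$, such that
\begin{align}\label{eq:family}
\sum_{(I,W)}W^2|I|\lesssim\E,\quad\text{and each }y\in I_0\text{ satisfies }y\in I,\ w(y)\leq W\text{ for some }(I,W).
\end{align}

\medskip\noindent\textbf{Step 4.} \emph{The exact solution.} Let $p(y)=\alpha(x_y;\ell_*,w(y))$. By \eqref{eq:top} and \eqref{eq:consistent}, we can regard it as a real number within $1/2$ of $\alpha_0$. Given $y,y'\in I_0$, let $W\leq\delta_0\ell_*$ be the smallest dyadic number which is at least $w(y)$, $w(y')$ and $4|y-y'|$. Applying Lemma~\ref{l:overlap} to the tubes of shape $(\ell_*,W)$ at $x_y$ and $x_{y'}$, and then \eqref{eq:consistent}, we find
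\begin{align*}
|p(y)-p(y')|\leq C_2\big(|y-y'|+w(y)+w(y')\big).
\end{align*}
Consequently
\begin{align*}
q(y)=\inf_{y'\in I_0}\big[p(y')+C_2|y-y'|+C_2w(y')\big]
\end{align*}
is $C_2$-Lipschitz and satisfies $|q(y)-p(y)|\leq C_2w(y)$. Both properties persist if we truncate $q$ so that it takes values in $J$, within $1/2$ of $\alpha_0$. For small $c_2>0$, the map
\begin{align*}
\Psi(t,y)=x_y+t\,\frac{e(q(y))}{\cos(q(y)-\alpha_0)},\qquad|t|\leq c_2,\ y\in I_0,
\end{align*}
is bi-Lipschitz, and its image contains a fixed disk $B_{c_0}$. The formula $\bar\theta(\Psi(t,y))=q(y)$ defines a $C$-Lipschitz exact function.

For each pair $(I,W)$, cut $I$ into at most $3|I|/W$ intervals $I'$ of length at most $W/2$. Keep those which contain a point $y'\in I_0$ with $w(y')\leq W$. By \eqref{eq:family} they cover $I_0$. For $y\in I'\cap I_0$ we have $|q(y)-\alpha(x_{y'};\ell_*,W)|\lesssim W$. So, if $c_2$ is small enough, $\Psi([-c_2,c_2]\times(I'\cap I_0))$ is contained in the flat tube of shape $(\ell_*,W)$ at $x_{y'}$, and the integral of $|\theta-\bar\theta|^2$ over this set is at most $CW^3$. Summing and using \eqref{eq:family},
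\begin{align*}
\int_{B_{c_0}}|\theta-\bar\theta|^2\,dx\lesssim\sum_{(I,W)}\frac{|I|}W\,W^3\lesssim\E.&\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorems~\ref{t:grad}, \ref{t:main} and~\ref{t:AG}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Estimate \eqref{eq:mainX} follows from \eqref{eq:main} by choosing $\theta$ with $|N|=\dist(X,K)$. Indeed $N$ is bounded, so $\omega\lesssim|N|^{4/3}$ and $\int|N|^2\lesssim\E(B_1)$.

Suppose that \eqref{eq:main} fails. Then there is a sequence $(X_j,\theta_j)$ such that the infimum of the left-hand side over all exact $\bar\theta$ exceeds $j\,\E_j(B_1)$. Necessarily $0<\E_j(B_1)\to0$. By Lemma~\ref{l:compact} we may assume $\theta_j\to\theta_\infty$ in $L^4(B_1)$, with $\theta_\infty$ exact. We will prove \eqref{eq:main} for large $j$, with a constant independent of $j$. We drop the index and write $\E=\E_j(B_1)$.

\medskip\noindent\textbf{Step 1.} \emph{Gluing.} Consider finitely many disks $B^i=B_{r_i}(x_i)\subset B_1$ with bounded overlap, such that intersecting disks have comparable radii and the disks $\frac{c_0}2B^i$ cover an open set $\Omega$. Assume that $\osc(B^i)\leq\e_0$. Assume also that there is a function $\theta_*$, which is $C/r_i$-Lipschitz on each $B^i$, such that
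\begin{align*}
\zeta=\max_i\Big(\fint_{B^i}|\theta-\theta_*|^2\,dx+\frac\E{r_i}\Big)^{1/4}
\end{align*}
is small. Proposition~\ref{p:local} provides $C/r_i$-Lipschitz exact functions $\bar\theta_i$ on $c_0B^i$ with
\begin{align*}
\int_{c_0B^i}|\theta-\bar\theta_i|^2\,dx\lesssim r_i\,\E.
\end{align*}
Interpolating between the $L^2$ and Lipschitz bounds gives $|\bar\theta_i-\theta_*|\lesssim\zeta$, so we can regard these differences as small real numbers. Let $\chi_i$ be a partition of unity on $\Omega$, supported in $c_0B^i$, with $|\nabla\chi_i|\lesssim1/r_i$. We set
\begin{align*}
\tilde\theta=\theta_*+\sum_i\chi_i(\bar\theta_i-\theta_*),\qquad g=e(\tilde\theta)\cdot\nabla\tilde\theta .
\end{align*}
Since $e(\bar\theta_i)\cdot\nabla\bar\theta_i=0$ and $\sum\nabla\chi_i=0$, on $\Omega\cap c_0B^i$ we have $r_i|g|\lesssim\sum_l|\bar\theta_l-\bar\theta_i|$, the sum running over the disks $c_0B^l$ that contain the point. Hence, on that set,
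\begin{align}\label{eq:glue}
r_i|\nabla\tilde\theta|\lesssim1,\qquad|\tilde\theta-\theta_*|+r_i|g|\lesssim\zeta,\qquad\int_{\Omega\cap c_0B^i}\big(|\theta-\tilde\theta|^2+r_i^2g^2\big)\,dx\lesssim r_i\,\E .
\end{align}

\medskip\noindent\textbf{Step 2.} \emph{The case where $\theta_\infty$ is locally Lipschitz in $B_{3/4}$.} We apply Step~1 with $\Omega=B_{7/10}$, $\theta_*=\theta_\infty$ and disks of a small fixed radius. Then $\zeta\to0$ as $j\to\infty$. So $\tilde\theta$ is uniformly Lipschitz, $\|g\|_\infty\to0$, and $\int_\Omega(|\theta-\tilde\theta|^2+g^2)\,dx\lesssim\E$. We lift $\tilde\theta$ to a real-valued function.

For $x\in B_{3/5}$, let $L(x)$ be the maximal arc in $\overline B_{2/3}$ of the integral curve of $e(\tilde\theta)$ through $x$. Let $O(x)$ be the oscillation of $\tilde\theta$ on $L(x)$. The flow of $e(\tilde\theta)$ is uniformly bi-Lipschitz, so by Fubini's theorem the derivative of $\tilde\theta$ along almost every arc is $g$. By continuity, $\tilde\theta$ is $\|g\|_\infty$-Lipschitz along every arc. Thus $L(x)$ is $C^1$-close to a chord, and it meets $\partial B_{2/3}$ transversally at two points which depend continuously on $x$. Moreover $O\leq2\|g\|_\infty$, and $O(x)\leq\int_{L(x)}|g|$ for a.e.\ $x$. Using the flow once more,
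\begin{align*}
\int_{B_{3/5}}O^2\,dx\lesssim\int_\Omega g^2\,dx\lesssim\E .
\end{align*}

Let $S(x)$ be the chord joining the endpoints of $L(x)$. Its direction is a value taken by $\tilde\theta$ on $L(x)$. Distinct arcs are disjoint, so their endpoints do not interlace on the circle, and the corresponding chords are disjoint too. The orthogonal projection $\Pi(x)$ of $x$ onto $S(x)$ is continuous, and $|\Pi(x)-x|\leq2O(x)\to0$. By Brouwer's theorem, $\Pi(B_{3/5})\supset B_{11/20}$ for large $j$.

Thus every point of $B_{11/20}$ lies on exactly one chord, and we let $\bar\theta$ be the direction of that chord. This function is uniformly close to $\tilde\theta$, and the chords do not cross in $B_{2/3}$, so $\bar\theta$ is uniformly Lipschitz. It is constant along the chords, hence exact. For $x\in B_{1/2}$,
\begin{align*}
|\bar\theta(x)-\tilde\theta(x)|\leq|\bar\theta(x)-\bar\theta(\Pi(x))|+O(x)\lesssim O(x),
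\end{align*}
and \eqref{eq:main} follows.

\medskip\noindent\textbf{Step 3.} \emph{The vortex case: finding the center.} By Lemma~\ref{l:exact}, it remains to treat $k=2$ and $\theta_\infty=V_{z_\infty}$, with $z_\infty\in B_{3/4}$. Here $V_z=\arg(\cdot-z)+\tau$ for a fixed $\tau\in\{0,\pi\}$.

For every small $\beta>0$ there is $\e>0$ such that the conditions
\begin{align}\label{eq:vortex}
\fint_{B_r(z)}|\theta-V_z|^2\,dx\leq\beta^2,\qquad\E(B_r(z))\leq\e r
\end{align}
imply that the first of them also holds for $(z',r/2)$, for some $z'$ with $|z'-z|\leq C\beta r$. Indeed, an exact function on $B_1$ within $L^2$ distance $C\beta$ of $V_0$ cannot satisfy \eqref{eq:lip}. It is therefore a vortex $V_{z'}$, with the same $\tau$ and with $|z'|\leq C\beta$. The claim follows from Lemma~\ref{l:compact} by contradiction.

For large $j$, \eqref{eq:vortex} holds for $(z_\infty,1/4)$. We iterate as long as $r\geq\rho:=\E/\e$, and call $z$ the last center. It lies within $2C\beta r$ of the center used at scale $r$. Since $\fint_{B_r(z)}|V_z-V_{z'}|^2\lesssim|z-z'|/r$, we obtain $z\in B_{13/16}$ and
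\begin{align}\label{eq:allscales}
\fint_{B_r(z)}|\theta-V_z|^2\,dx\lesssim\beta\quad\text{for }\rho\leq r\leq\tfrac18,\qquad\int_{B_1}|\theta-V_z|^2\,dx\lesssim\beta .
\end{align}

We apply Step~1 with $\theta_*=V_z$ and $\Omega=B_{7/8}\setminus\overline B_{2\rho}(z)$, using a Whitney cover with radii $r_i=\lambda|x_i-z|$. We first fix $\lambda$ so small that $V_z$ oscillates by at most $\e_0/2$ on each $B^i$. We then fix $\beta$, and finally $\e$, small enough. By \eqref{eq:allscales} and $\E/r_i\leq\e/\lambda$, the hypotheses of Step~1 hold and $\zeta$ is as small as we wish. In particular $\psi=\tilde\theta-V_z$ satisfies $|\psi|\leq1/10$. Write $r=|x-z|$. There are boundedly many disks at each dyadic scale, so \eqref{eq:glue} gives
\begin{align}\label{eq:weighted}
\int_\Omega\big(|\theta-\tilde\theta|^2+r^{3/2}g^2\big)\,dx\lesssim\E\sum_i\big(r_i+r_i^{1/2}\big)\lesssim\E .
\end{align}

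\medskip\noindent\textbf{Step 4.} \emph{The vortex case: relative entropy.} With $\phi=\arg(x-z)$, consider the vector field
\begin{align*}
\Phi=\int_0^\psi s\,e(\phi+s)\,ds=\int_\phi^{\phi+\psi}(s-\phi)\,e(s)\,ds .
\end{align*}
Since $\nabla\phi=n(\phi)/r$ and $\phi+\psi=\tilde\theta-\tau$, we have
\begin{align*}
\dv\Phi=\pm\psi g-\frac{1-\cos\psi}r,\qquad\Phi\cdot e(\phi)\leq\frac{\psi^2}2 .
\end{align*}
As $|\psi|\leq1/10$, it follows that
\begin{align*}
\dv(r^{1/2}\Phi)\leq r^{1/2}|\psi g|-\tfrac15\,r^{-1/2}\psi^2 .
\end{align*}
We integrate this over $\Omega$. On $\partial B_{7/8}$ the outer normal makes an angle at most $\arcsin(13/14)<\pi/2-1/10$ with $e(\phi)$, so the outgoing flux of $\Phi$ is nonnegative there. The inner circle contributes $O(\rho^{3/2})$. By Young's inequality and \eqref{eq:weighted},
\begin{align*}
\int_\Omega r^{-1/2}\psi^2\,dx\lesssim\int_\Omega r^{3/2}g^2\,dx+\rho^{3/2}\lesssim\E .
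\end{align*}
The disk $B_{2\rho}(z)$ has area $O(\E^2)$. Using \eqref{eq:weighted} again, we conclude that \eqref{eq:main} holds with $\bar\theta=V_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:grad}]
We have $|Du|\leq2\dist(Du,K)$ wherever $|Du|\geq2\max_{B\in K}|B|$. So the Lipschitz truncation of \cite[Proposition~A.1]{FJM02} provides $\tilde u$ with
\begin{align*}
|D\tilde u|\leq M(K),\qquad\|Du-D\tilde u\|_{L^2(B_1)}\lesssim\|\dist(Du,K)\|_{L^2(B_1)} .
\end{align*}
It remains to apply \eqref{eq:mainX} to $X=D\tilde u$ and to use H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:AG}]
Let $\gamma(\theta)=\Sigma(e^{i\theta})$, that is, $\gamma(\theta)\xi=\frac12e^{i\theta}\xi-\frac16e^{3i\theta}\bar\xi$. Up to a rotation, this is the curve of \cite{LLP20}. We compute $\gamma'(\theta)=-e^{2i\theta}\otimes n(\theta)$, and
\begin{align*}
\det(\gamma(\theta+s)-\gamma(\theta))=\sin^2\tfrac s2-\tfrac19\sin^2\tfrac{3s}2=\tfrac89\sin^4\tfrac s2\,\big(3-2\sin^2\tfrac s2\big).
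\end{align*}
So this curve satisfies our assumptions, with $k=2$. If $\bar\theta$ is exact in $B_{1/2}$, then $e(\bar\theta)$ is the gradient of a zero-energy state, by Lemma~\ref{l:exact} and the identity $\curl e(\bar\theta)=e(\bar\theta)\cdot\nabla\bar\theta$. The first estimate is now Theorem~\ref{t:main} for $X=\Sigma(\nabla\varphi)$ and $\theta=\arg\nabla\varphi$.

For the second, let $p=\nabla\varphi$ and $\theta=\arg p$, chosen arbitrarily where $p=0$. The curl of a matrix field $\xi\mapsto f\xi+h\bar\xi$ is a constant multiple of $\bar\partial f-\partial h$. Since $\partial p=\bar\partial\bar p$, for $\Sigma(p)$ this expression equals $(1-|p|^2)\,\bar\partial p$. Take a smooth cut-off $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and set $X=\chi(|p|)\Sigma(p)$. Then $X$ is bounded, and
\begin{align*}
|\curl X|\lesssim\big|1-|p|^2\big|\,|D^2\varphi|,\qquad\text{so that}\quad\mu(B_1)\lesssim AG_\e(\varphi).
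\end{align*}
The matrix $N=X-\gamma(\theta)$ has the form $\xi\mapsto\lambda_1e^{i\theta}\xi+\lambda_2e^{3i\theta}\bar\xi$, with \emph{real} coefficients $|\lambda_1|,|\lambda_2|\lesssim|1-|p|^2|$. Since $\gamma'(\theta)$ has the same form with imaginary coefficients, $\cof\gamma'(\theta):N=0$. Hence $\int_{B_1}\omega\,dx\lesssim\e\,AG_\e(\varphi)$. We conclude with \eqref{eq:main} and the inequality $|p-e(\bar\theta)|\leq|1-|p|^2|+|\theta-\bar\theta|$.
\end{proof}

\section{Two examples of optimality}\label{s:examples}

Fix an interior point $\alpha\in J$, let $\delta>0$ be small, and set $A_\pm=\gamma(\alpha\pm\delta)$. By \eqref{eq:expand}, the matrix $A_+-A_-$ has norm of order $\delta$ and determinant of order $\delta^4$. So there is a unit vector $\xi$ with
\begin{align*}
|(A_+-A_-)\xi|\lesssim\delta^3 .
\end{align*}

\paragraph{Fine laminates.} The matrix $\tilde A_+=A_+-(A_+-A_-)\xi\otimes\xi$ is rank-one connected to $A_-$. Let $Du_j$ alternate between $\tilde A_+$ and $A_-$ on parallel strips of width $1/j$. Then $\dist(Du_j,K)\lesssim\delta^3$ everywhere. The exact solutions in $B_{1/2}$ form a compact subset of $L^2$ by Lemma~\ref{l:compact}, whereas $Du_j$ oscillates with amplitude of order $\delta$. Therefore
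\begin{align*}
\liminf_{j\to\infty}\ \inf_{Dv\in K}\|Du_j-Dv\|_{L^2(B_{1/2})}\gtrsim\delta .
\end{align*}
Letting $\delta\to0$ shows that the exponent $1/3$ in Theorem~\ref{t:grad} cannot be increased, even if the distance to $K$ is measured in $L^\infty$. The same holds for the exponent $2/3$ in \eqref{eq:mainX}.

\paragraph{A weak jump.} Let $X=A_\pm$ on the two sides of the line $\R\xi$. Then $X\in K$ and $|\curl X|(B_1)\lesssim\delta^3$. By Lemma~\ref{l:exact} and \eqref{eq:lip}, an exact solution $Dv$ in $B_{1/2}$ is either a vortex centered in $B_{3/8}$, or is $C$-Lipschitz in $B_{1/4}$. In the first case it lies at a fixed distance from $X$. In the second it differs from $X$ by at least $\delta/C$ on a set of area at least $\delta/C$ next to the jump. In both cases
\begin{align*}
\int_{B_{1/2}}|X-Dv|^2\,dx\gtrsim\delta^3 ,
\end{align*}
so the linear dependence on $|\curl X|$ is optimal.

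For Theorem~\ref{t:AG}, take $\varphi=x_1\cos\delta+|x_2|\sin\delta$. Its entropy production is of order $\delta^3$, and the same argument bounds its squared distance to the zero-energy states from below by $\delta^3/C$. This function is also the limit, as $\e\to0$, of
\begin{align*}
\varphi_\e=x_1\cos\delta+\e\log\cosh(x_2\sin\delta/\e),
\end{align*}
and $AG_\e(\varphi_\e)\lesssim\delta^3$. So the linear dependence on $AG_\e$ is optimal as well.

\begin{thebibliography}{99}

\bibitem{ADM99} L.~Ambrosio, C.~De Lellis and C.~Mantegazza, Line energies for gradient vector fields in the plane, \emph{Calc. Var. Partial Differential Equations} 9 (1999).

\bibitem{B26} M.~Borken, A characterization of submanifolds of $\R^{m\times n}$ satisfying optimal rigidity estimates, arXiv:2609.13218.

\bibitem{CP98} L.~A. Caffarelli and I.~Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form, \emph{Comm. Pure Appl. Math.} 51 (1998).

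\bibitem{CLM21} A.~A. Contreras Hip, X.~Lamy and E.~Marconi, Generalized characteristics for finite entropy solutions of Burgers' equation, arXiv:2109.08683.

\bibitem{D79} C.~M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979).

\bibitem{DOW04} C.~De Lellis, F.~Otto and M.~Westdickenberg, Minimal entropy conditions for Burgers equation, \emph{Quart. Appl. Math.} 62 (2004), 687--700.

\bibitem{FJM02} G.~Friesecke, R.~D. James and S.~M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, \emph{Comm. Pure Appl. Math.} 55 (2002), 1461--1506.

\bibitem{JOP02} P.-E. Jabin, F.~Otto and B.~Perthame, Line-energy Ginzburg--Landau models: zero-energy states, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 1 (2002).

\bibitem{JK00} W.~Jin and R.~V. Kohn, Singular perturbation and the energy of folds, \emph{J. Nonlinear Sci.} 10 (2000).

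\bibitem{LLP20} X.~Lamy, A.~Lorent and G.~Peng, Rigidity of a non-elliptic differential inclusion related to the Aviles--Giga conjecture, \emph{Arch. Ration. Mech. Anal.} 238 (2020).

\bibitem{LLP24} X.~Lamy, A.~Lorent and G.~Peng, Quantitative rigidity of differential inclusions in two dimensions, \emph{Int. Math. Res. Not.} (2024), no.~8, 6325--6349.

\bibitem{LLP24b} X.~Lamy, A.~Lorent and G.~Peng, On regularity and rigidity of $2\times2$ differential inclusions into non-elliptic curves, arXiv:2404.02121.

\bibitem{LM22} X.~Lamy and E.~Marconi, Stability of the vortex in micromagnetics and related models, arXiv:2209.09662.

\bibitem{LO18} X.~Lamy and F.~Otto, On the regularity of weak solutions to Burgers' equation with finite entropy production, arXiv:1704.07633.

\bibitem{L14} A.~Lorent, A quantitative characterisation of functions with low Aviles Giga energy on convex domains, arXiv:0902.0154.

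\bibitem{MSZ14} S.~M\"uller, L.~Scardia and C.~I. Zeppieri, Geometric rigidity for incompatible fields, and an application to strain-gradient plasticity, \emph{Indiana Univ. Math. J.} 63 (2014).

\bibitem{S93} V.~\v Sver\'ak, On Tartar's conjecture, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).

\end{thebibliography}

\end{document}
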